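\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Gbf}{\mathbf{G}}
\newcommand{\Nbf}{\mathbf{N}}
\newcommand{\Pbf}{\mathbf{P}}
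\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\lfrak}{\mathfrak{l}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\aj}{\mathrm{aj}}
\newcommand{\ra}{\rightarrow}
\newcommand{\bsh}{\backslash}

\title{A note on the Torelli locus in unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a unitary Shimura variety of signature $(a,b)$ over an imaginary quadratic field meets the open Torelli locus in dimension at most $3\min(a,b)$, a bound which is attained for every value of $\min(a,b)$. Over an arbitrary CM field we bound the dimension of a family of simple Jacobians by three times the largest rank of an irreducible factor of the symmetric domain.
\end{abstract}

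\maketitle

\tableofcontents

\section{Introduction}\label{sec-introduction}

Write $\Mcal_g$ and $\Acal_g$ for the complex moduli spaces of smooth curves of genus $g\geq2$ and of principally polarized abelian varieties of dimension $g$, both with a fixed level at least $3$. The Jacobians of smooth curves form the open Torelli locus $\Tcal_g^\circ\subset\Acal_g$.

Let $K$ be a CM field. An abelian variety $A$ has multiplication by $K$ if a unital homomorphism $K\ra\mathrm{End}(A)\otimes\Qbb$ is given. Each embedding $\sigma:K\ra\Cbb$ then has an eigenspace in $H^1(A,\Cbb)$, and the Hodge numbers $(a_\sigma,b_\sigma)$ of these eigenspaces form the signature. By a unitary Shimura subvariety $M\subset\Acal_g$ we mean the image of a connected moduli space of principally polarized abelian varieties with such a multiplication, the Rosati involution inducing complex conjugation on $K$. The symmetric domain of $M$ is the product, over the pairs $\{\sigma,\bar\sigma\}$, of the domains of the groups $\mathrm{SU}(a_\sigma,b_\sigma)$. The largest rank of a factor is
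$$k(M):=\max_\sigma\,\min(a_\sigma,b_\sigma).$$

\begin{problem}\label{problem}
How large can the dimension of $M\cap\Tcal_g^\circ$ be? In other words, on how many moduli can a curve depend if its Jacobian has multiplication by $K$ with a prescribed signature?
\end{problem}

This is the unitary case of the question studied by Ciliberto, van der Geer and Teixidor i Bigas \cite{cgt,cg}, who showed that curves whose Jacobians have a non-trivial endomorphism depend on at most $2g-2$ moduli. Much of the later work, surveyed in \cite{moonen-oort}, asks whether a whole Shimura variety can lie in the closure of $\Tcal_g^\circ$ and meet $\Tcal_g^\circ$. See \cite{hain,dejong-zhang}, and \cite{chen-lu-zuo} for the unitary case. A recent preprint of J.~Chen \cite{chen} excludes this in positive dimension for $g\geq1000$, and the dimension of totally geodesic subvarieties is bounded linearly in $g$ in \cite{cfg}. These results do not bound a component of $M\cap\Tcal_g^\circ$, which need not be totally geodesic. We give a bound which involves neither $g$ nor $\dim M$.

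\begin{theorem}[rank bound]\label{main theorem}
Let $M\subset\Acal_g$ be a unitary Shimura subvariety attached to a CM field $K$, and let $Z$ be an irreducible subvariety of $M\cap\Tcal_g^\circ$.

(1) If $K$ is imaginary quadratic, then $\dim Z\leq 3k(M)$.

(2) The inequality $\dim Z\leq 3k(M)$ holds for every $K$ if the Jacobian at a very general point of $Z$ is simple, or isogenous to a power of a simple abelian variety.

(3) In all cases $\dim Z\leq 3g/[K:\Qbb]$.
\end{theorem}

For every $k\geq1$, cyclic triple covers of the line give equality in (1) and (2) with $k(M)=k$ (Example~\ref{trigonal}). Thus in these two cases the answer to Problem~\ref{problem}, as a function of the rank $k$, is exactly $3k$. We do not determine the maximum for each individual $M$, and we do not know whether the hypothesis in (2) can be removed. In rank one the theorem reads as follows.

\begin{corollary}
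If the symmetric domain of $M$ is a product of complex balls, then a family of curves with Jacobians in $M$ and with simple very general Jacobian has at most three moduli. A Picard modular variety of signature $(g-1,1)$ meets $\Tcal_g^\circ$ in dimension at most three.
\end{corollary}

The proof has three steps.
\begin{enumerate}
\item[Step 1]
We attach an integer $\rho_j$ to each $\Qbb$-simple factor of the monodromy group and reduce to the inequality $\dim Z\leq3\sum\rho_j$. By induction on the dimension, applied to the fibres of the maps to the corresponding Shimura varieties, we may assume that each of these maps has large image.

\item[Step 2]
On an eigenspace of signature $(p,q)$ with $p>q$, keeping the periods of a holomorphic form constant imposes only $q$ conditions. In a counterexample we can therefore fix the periods of three forms along a subvariety of positive dimension. One period of the Ceresa cycle is then constant as well. The mixed Ax--Schanuel theorem shows that the corresponding component of the Ceresa normal function is locally constant.

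\item[Step 3]
The components which involve the eigenspaces of signature $(q,p)$ are not reached in this way. We show that the partial vanishing nevertheless makes a certain space of vectors on the zero set of a holomorphic form stable under multiplication by the derivatives of its relative periods. This forces two of these derivatives to coincide, and it follows that a moving factor of the Jacobian is constant.
\end{enumerate}

The adjoint form used in Step 3 and its relation to the Ceresa cycle are due to Collino and Pirola \cite{collino-pirola}. The use of deformations which annihilate two holomorphic forms, followed by an argument of Castelnuovo--de Franchis type, goes back to Pirola \cite{pirola}; see also \cite{pirola-torelli}. Step 2 is analogous to Nori's vanishing theorem for Abel--Jacobi images on generic abelian varieties \cite{nori}. The mixed Ax--Schanuel theorem was applied to the Ceresa normal function by Gao and Zhang \cite{gao-zhang}.

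Section~\ref{sec-preliminaries} contains the facts on monodromy and on the Ceresa cycle that we need. The three steps are carried out in Section~\ref{sec-proof}.

\subsection*{Convention and notations}
All varieties are complex. A very general point is one outside a countable union of proper closed analytic subsets. Holomorphic $1$-forms on a curve $C$ are identified with their cohomology classes, and $\langle u,v\rangle=\int_Cu\wedge v$. The connected monodromy group of a local system is the identity component of the Zariski closure of its monodromy.

\section{Preliminaries on families of Jacobians}\label{sec-preliminaries}

Throughout, $f:\Ccal\ra S$ is a smooth projective family of curves of genus $g\geq2$. The base $S$ is smooth, connected and quasi-projective of dimension $d$, and the moduli map is quasi-finite.

Fix a small open ball $\Omega\subset S$. We identify the groups $H^1(C_t,\Qbb)$, $t\in\Omega$, with one vector space $H$, and write $F_t\subset H_\Cbb$ for the holomorphic forms on $C_t$. For $\xi\in T_tS$ and $\omega\in F_t$, let $\xi\omega\in H^{0,1}(C_t)$ be the cup product of $\omega$ with the Kodaira--Spencer class of $\xi$. This is the derivative of the period map.

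Let $\Pbf\subset\mathrm{GL}(H)$ be the generic Mumford--Tate group and $\Gbf$ the connected monodromy group. Neither these groups nor $d$ change when $S$ is replaced by a connected variety \'etale over it. We therefore assume that $f$ has a section $o$ and that the monodromy lies in a neat arithmetic subgroup of $\Gbf(\Qbb)$.

\begin{theorem}[Deligne, Andr\'e \cite{andre}]\label{normality}
For an admissible graded-polarizable variation of mixed $\Zbb$-Hodge structures on a smooth connected variety, the connected monodromy group is normal in the generic Mumford--Tate group. For a pure variation it is semi-simple.
\end{theorem}

Let $\Gbf_1,\dots,\Gbf_\ell$ be the $\Qbb$-simple factors of $\Gbf$, with Lie algebras $\gfrak_j$, and put $\gfrak=\bigoplus\gfrak_j$. The $\gfrak_j$ are ideals of $\Lie\,\Pbf$. At each $t\in\Omega$ they carry Hodge structures of type $\{(-1,1),(0,0),(1,-1)\}$. We write $\pfrak_j=\gfrak_j^{-1,1}$ and $\pfrak=\bigoplus\pfrak_j$, the point $t$ being understood.

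The period map takes values in the symmetric domain $\prod\Dcal_j$ of $\Gbf$. In particular each $\xi\in T_tS$ acts on $F_t$ through an element of $\pfrak$. For $I\subset\{1,\dots,\ell\}$, projection to $\Dcal_I=\prod_{j\in I}\Dcal_j$ gives a map to an arithmetic quotient
$$\pi_I:S\ra\Gamma_I\bsh\Dcal_I,$$
which is algebraic by Borel's theorem \cite{borel}. Let $\delta(I)$ be the dimension of its image.

If $\pi_I$ is constant on a subvariety of $S$, then the monodromy of this subvariety has discrete and relatively compact image in $\prod_{j\in I}\Gbf_j^\ad(\Rbb)$, so this image is finite. Hence $\delta(I)>0$ for $I\neq\emptyset$. By the Torelli theorem, $\delta(\{1,\dots,\ell\})=d$.

\begin{lemma}[non-compact factors]\label{decomposition}
Let $\lfrak$ run over the non-compact simple ideals of $\gfrak_\Rbb$. Put $H_\lfrak=\lfrak H_\Cbb$, and let $H_0$ be the subspace killed by all the $\lfrak$.

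(1) There is an orthogonal decomposition $H_\Cbb=H_0\oplus\bigoplus_\lfrak H_\lfrak$, compatible with the Hodge decomposition at every $t\in\Omega$. The ideal $\lfrak$ kills $H_{\lfrak'}$ for $\lfrak'\neq\lfrak$, and $\pfrak$ kills $H_0$.

(2) All $\lfrak_\Cbb$-submodules of $H_\lfrak$, and all homomorphisms between them, are compatible with the Hodge decomposition at every $t\in\Omega$.
\end{lemma}

\begin{proof}
The Weil operator induces an inner Cartan involution of $\Gbf^\ad_\Rbb$. So the simple ideals of $\gfrak_\Rbb$ are absolutely simple, and the non-compact ones are those with non-zero $(-1,1)$-part.

An irreducible $\Pbf_\Cbb$-submodule $Q$ of $H_\Cbb$ is a tensor product of irreducible modules over the simple ideals and the centre of $\Lie\,\Pbf_\Cbb$. Its Hodge grading is the tensor product of gradings of the factors. A factor on which some $\lfrak$ acts non-trivially has at least two degrees, whereas $Q$ has at most two. Hence at most one $\lfrak$ acts non-trivially on $Q$, and in that case every other factor has a single degree. This gives (1), the orthogonality being a consequence of the invariance of the pairing.

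It also shows that an irreducible submodule of $H_\lfrak$ is the direct sum of the kernels of $\lfrak^{1,-1}$ and $\lfrak^{-1,1}$ on it, and that these have types $(1,0)$ and $(0,1)$. This gives (2).
\end{proof}

\begin{definition}[blocks]
A \emph{block} of $\lfrak$ is an irreducible $\lfrak_\Cbb$-submodule $U$ of $H_\lfrak$. Its \emph{type} is $(\dim U^{1,0},\dim U^{0,1})$, and $m(U)\geq1$ is the smaller of these two numbers. We put
$$\rho_j=\max\{m(U):U\text{ is a block of some }\lfrak\subset\gfrak_{j,\Rbb}\}.$$
\end{definition}

\begin{theorem}[{Satake \cite{satake}; see also \cite[1.3]{deligne}}]\label{satake}
A block $U$ of $\lfrak$ is one of the following:

(1) the standard representation of $\lfrak\simeq\su(p,q)$ or its dual, of type $(p,q)$ or $(q,p)$;

(2) an exterior power of the standard representation of $\lfrak\simeq\su(n,1)$, with Hodge numbers $\binom nr$ and $\binom n{r-1}$ for some $2\leq r\leq n-1$;

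(3) the standard representation of $\mathfrak{sp}_{2n}(\Rbb)$ or $\mathfrak{so}^*(2n)$, or a spin or half-spin representation of $\mathfrak{so}(n,2)$. In these cases $\dim U^{1,0}=\dim U^{0,1}$.
\end{theorem}

\begin{definition}[good blocks]
We call $\lfrak$ \emph{unbalanced} if $\lfrak\simeq\su(p,q)$ with $p>q\geq1$ and all its blocks are as in Theorem~\ref{satake}(1). Its blocks of type $(p,q)$ are then called \emph{large}, and their sum is denoted by $B_\lfrak$. A block is \emph{good} if it is large, or if it belongs to an ideal which is not unbalanced.
\end{definition}

The large blocks of an unbalanced $\lfrak$ are mutually isomorphic and not self-dual, and the other blocks are dual to them. So $B_\lfrak$ is Lagrangian in $H_\lfrak$.

For a good block $U$ of $\lfrak\subset\gfrak_{j,\Rbb}$ we have
\begin{equation}\label{cost}
\dim\pfrak_ju\leq\rho_j\quad\text{and}\quad\pfrak_iu=0\ \ (i\neq j)\qquad\text{for all }u\in U^{1,0}.
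\end{equation}
Indeed, either $\dim U^{0,1}=m(U)$, or $\lfrak\simeq\su(n,1)$ has a block as in Theorem~\ref{satake}(2). In the second case $\dim\lfrak^{-1,1}=n\leq\rho_j$.

\begin{lemma}[comparison with the signature]\label{signature}
Suppose that the Jacobian $J$ at a very general point has multiplication by a CM field $K$, with signature $(a_\sigma,b_\sigma)$. Put $k=\max_\sigma\min(a_\sigma,b_\sigma)$. Then $\sum\rho_j\leq g/[K:\Qbb]$. If $K$ is imaginary quadratic, or if $J$ is isogenous to a power of a simple abelian variety, then $\sum\rho_j\leq k$.
\end{lemma}

\begin{proof}
The eigenspaces $H_\sigma\subset H_\Cbb$ are $\Pbf$-stable of dimension $2g/[K:\Qbb]$. Each is a direct sum of blocks and a subspace of $H_0$, and the sum of $m(U)$ over these blocks is at most $\min(a_\sigma,b_\sigma)$. For each $j$ choose a block $U_j$ belonging to $\gfrak_j$, with $m(U_j)=\rho_j$ and contained in some $H_\sigma$.

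If $K$ is imaginary quadratic, complex conjugation allows us to take all the $U_j$ in the same $H_\sigma$. Hence $\sum\rho_j\leq k$.

If $J$ is isogenous to a power of a simple abelian variety, then the irreducible $\Pbf_\Cbb$-constituents of $H_\Cbb$ are Galois conjugate. So every $\gfrak_j$ acts non-trivially on every constituent. By the tensor product decomposition of the constituents, $U_j$ occurs in its eigenspace with multiplicity at least $2^{\ell-1}$. Hence $\sum\rho_j\leq\ell k/2^{\ell-1}\leq k$.

In general, fix $\sigma$. After applying an automorphism of $\Cbb$ to $U_j$, we find in $H_\sigma$ an irreducible submodule of dimension $\dim U_j\geq2\rho_j$ for some simple ideal of $\gfrak_{j,\Cbb}$. These $\ell$ ideals commute. The irreducible modules over their sum are tensor products, and a product of integers $\geq2$ is at least their sum. Hence $\dim H_\sigma\geq2\sum\rho_j$.
\end{proof}

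\begin{example}[cyclic triple covers]\label{trigonal}
Let $k\geq1$, and let $P$ be a separable polynomial of degree $3k+3$. The curve $y^3=P(x)$ has genus $3k+1$, and its Jacobian has multiplication by $\Qbb(\sqrt{-3})$. The two eigenspaces of holomorphic forms have the bases
$$x^i\,dx/y^2\quad(0\leq i\leq2k),\qquad x^i\,dx/y\quad(0\leq i\leq k-1).$$
So the signature is $(2k+1,k)$. The curves depend on $3k$ moduli, since each has only finitely many automorphisms. The very general Jacobian is simple by \cite{zarhin}.
\end{example}

We now turn to the Ceresa cycle. Over $\Omega$, identify all the Jacobians with the real torus $\Tbb=H_1(C_t,\Rbb)/H_1(C_t,\Zbb)$. The Abel maps based at $o$ give a $C^\infty$ map $\aj:f^{-1}(\Omega)\ra\Tbb$. View $\bigwedge^\bullet H_\Cbb$ as the space of translation invariant forms on $\Tbb$. For $u\in H_\Cbb$ put $\hat u=\aj^*u$. This is a closed $1$-form whose restriction to each fibre is the harmonic representative of $u$.

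\begin{definition}[Ceresa normal function, cf. \cite{hain-torelli}]
Let $V=(\bigwedge^3H)^\vee(-1)$. It has weight $-1$, and $F^0V$ is the annihilator of $F^2\bigwedge^3H_\Cbb$. Let $\nu_t\in V_\Rbb$ be integration over a $3$-chain in $\Tbb$ which varies continuously with $t$ and has boundary $\aj(C_t)-(-1)_*\aj(C_t)$.

The Ceresa cycle defines an admissible variation of mixed Hodge structures on $S$ with an integral structure,
$$0\ra V\ra E\ra\Qbb\ra0.$$
For a suitable flat lift $e$ of $1$ over $\Omega$, the vector $e+\nu_t$ is the unique real lift of $1$ in $F^0E_t$.

Let $\widehat\Gbf$ be the connected monodromy group of $H\oplus E$. The kernel of $\widehat\Gbf\ra\Gbf$ acts by translations $e\mapsto e+r$. We identify it with a $\Gbf$-stable rational subspace $R\subset V$.
\end{definition}

\begin{lemma}\label{constant mod R}
The class of $\nu_t$ in $V_\Rbb/R_\Rbb$ does not depend on $t\in\Omega$.
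\end{lemma}

\begin{proof}
The group $R$ is the unipotent radical of $\widehat\Gbf$. By Theorem~\ref{normality} it defines a subvariation of $V$. The connected monodromy group of $E/R$ is a quotient of $\Gbf$, so this local system is semi-simple and its invariants surject onto $\Qbb$. By the theorem of the fixed part \cite{steenbrink-zucker}, the invariants form a constant subvariation of mixed Hodge structures. They therefore contain a flat real lift of $1$ which lies in $F^0$ everywhere. By uniqueness, this lift is the class of $e+\nu_t$.
\end{proof}

\begin{definition}[adjoint form, cf. \cite{collino-pirola}]
For $0\neq\omega\in F_t$ put $T_\omega=\{\xi\in T_tS:\xi\omega=0\}$. Given $\xi\in T_\omega$, choose a $C^\infty$ vector field $\tilde\xi$ of type $(1,0)$ along $C_t$ which lifts $\xi$. For a zero $P$ of $\omega$, and for $\beta\in F_t$ with $\xi\beta=0$, put
$$x_{\omega,\xi}(P)=\hat\omega(\tilde\xi)(P),\qquad\alpha_\xi(\omega,\beta)=\hat\omega(\tilde\xi)\,\beta-\hat\beta(\tilde\xi)\,\omega.$$
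Both expressions are independent of the lift and linear in $\xi$.
\end{definition}

\begin{lemma}\label{adjoint}
Let $\xi\in T_\omega$ and $\beta,\gamma\in F_t$.

(1) If $\xi\beta=0$, then $\alpha=\alpha_\xi(\omega,\beta)$ is a holomorphic form on $C_t$, and $\alpha(P)=x_{\omega,\xi}(P)\beta(P)$ at every zero $P$ of $\omega$.

(2) In this case $(\partial_\xi\nu)(\omega\wedge\beta\wedge u)=2\langle\alpha,u\rangle$ for all $u\in H_\Cbb$. In particular $\langle\alpha,u\rangle=0$ whenever $R$ annihilates $\omega\wedge\beta\wedge u$.

(3) If $\beta\gamma/\omega$ has only simple poles and $\langle\xi\beta,\gamma\rangle=0$, then $\sum_Px_{\omega,\xi}(P)\Res_P(\beta\gamma/\omega)=0$.
\end{lemma}

\begin{proof}
Since $\xi\omega=0$, we can extend $\omega$ to a local holomorphic section of the Hodge bundle whose flat derivative along $\xi$ vanishes. The integral of this section from $o$ is a multivalued holomorphic function on $\Ccal$. Its differential agrees with $\hat\omega$ on the subbundle $(df)^{-1}(\Cbb\xi)$ of $T\Ccal|_{C_t}$. Thus $\hat\omega$ is a holomorphic linear form on this subbundle. The same holds for $\hat\beta$ if $\xi\beta=0$. Computing $\alpha$ with local holomorphic lifts gives (1).

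For (2), note that $-1$ acts by $-1$ on invariant $3$-forms. Stokes' theorem and the vanishing of $\omega\wedge\beta$ on $C_t$ give
$$(\partial_\xi\nu)(\omega\wedge\beta\wedge u)=2\int_{C_t}\iota_{\tilde\xi}(\hat\omega\wedge\hat\beta\wedge\hat u)=2\int_{C_t}\alpha\wedge u.$$
By Lemma~\ref{constant mod R} we have $\partial_\xi\nu\in R_\Cbb$, which gives the last assertion of (2).

For (3), the Kodaira--Spencer class is represented by $\kappa=\bar\partial\tilde\xi$, and the function $\chi=\hat\omega(\tilde\xi)$ satisfies $\bar\partial\chi=\kappa\omega$. Apply Stokes' theorem to $\chi\beta\gamma/\omega$. It shows that the sum in (3) is a constant multiple of $\int_{C_t}\kappa\beta\wedge\gamma=\langle\xi\beta,\gamma\rangle$.
\end{proof}

\section{Proof of the main result}\label{sec-proof}

In view of Lemma~\ref{signature}, the statement to prove is the following.

\begin{theorem}\label{general bound}
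For every family $f:\Ccal\ra S$ as in Section~\ref{sec-preliminaries} we have $d\leq3(\rho_1+\dots+\rho_\ell)$.
\end{theorem}

Let $\Phi$ be the period map of $H\oplus E$ on $\Omega$, with values in the flag variety of Hodge filtrations. We use the mixed Ax--Schanuel theorem in the following form.

\begin{theorem}[{Chiu \cite{chiu}, Gao--Klingler \cite[Theorem 1.1 and the paragraph after it]{gao-klingler}}]\label{ax-schanuel}
Let $W$ be an irreducible analytic germ at $s\in\Omega$, and let $S'\subset S$ be its Zariski closure. Let $\widehat\Nbf$ be the connected monodromy group of $H\oplus E$ on the smooth locus of $S'$, based on a local branch of $S'$ containing $W$. Then $\Phi$ maps this branch into the orbit $O=\widehat\Nbf(\Cbb)\Phi(s)$, and
$$\dim S'-\dim W\geq\mathrm{codim}_O\,\overline{\Phi(W)}^{\mathrm{Zar}}.$$
\end{theorem}

We first pass to a counterexample in which every set of factors has many moduli.

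\begin{lemma}[induction on the dimension]\label{induction}
A counterexample to Theorem~\ref{general bound} with $d$ minimal has $\ell\geq1$ and satisfies
\begin{equation}\label{many moduli}
\delta(I)>3\sum_{j\in I}\rho_j\qquad\text{for every non-empty }I\subset\{1,\dots,\ell\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $d>0$, hence $\ell\geq1$. Let $S'$ be the smooth locus of the component of a fibre of $\pi_I$ through a very general point. Its dimension is $d-\delta(I)<d$, and its generic Mumford--Tate group is $\Pbf$. Its connected monodromy group is normal in $\Gbf$ by Theorem~\ref{normality}, and has trivial image in $\Gbf_j^\ad$ for $j\in I$. It is therefore a product of some of the $\Gbf_j$ with $j\notin I$. The numbers $\rho_j$ of these factors are the same for $S'$ as for $S$. Minimality gives $d-\delta(I)\leq3\sum_{j\notin I}\rho_j$. Together with $d>3\sum_j\rho_j$, this is \eqref{many moduli}.
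\end{proof}

For $v=(v_1,v_2,v_3)\in F_s^3$ we write $\pfrak_jv=\{(Av_1,Av_2,Av_3):A\in\pfrak_j\}$, and similarly $\pfrak v$.

\begin{proposition}[three forms with constant periods]\label{three forms}
Assume \eqref{many moduli}. Let $s\in\Omega$ be very general, and let $v\in F_s^3$ satisfy $\dim\pfrak_jv\leq3\rho_j$ for all $j$. Let $W$ be an irreducible component of the germ at $s$ of $\{t\in\Omega:v_1,v_2,v_3\in F_t\}$. Then $\dim W=d-\dim\pfrak v$, the germ $W$ is Zariski dense in $S$, and $R$ annihilates $v_1\wedge v_2\wedge v_3$.
\end{proposition}

\begin{proof}
We require that $s$ be Hodge generic for $H\oplus E$ and that every $\pi_I$ have maximal rank at $s$. These conditions do not depend on $v$.

Near $F_s$, the points of $\Gbf(\Cbb)F_s$ are the graphs $(1+A)F_s$ with $A\in\pfrak$. Such a graph contains all the $v_i$ if and only if $Av=0$. This is a linear condition of codimension $c=\dim\pfrak v$, so $\dim W\geq d-c$.

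Take $S'$, $\widehat\Nbf$ and $O$ as in Theorem~\ref{ax-schanuel}, and put $d'=\dim S'$. Since $s\in S'$ is Hodge generic, $\widehat\Nbf$ is normal in $\widehat\Gbf$. Its image in $\Gbf$ is therefore $\Nbf=\prod_{j\notin I}\Gbf_j$ for some $I$. Put $c'=\dim\big(\bigoplus_{j\notin I}\pfrak_j\big)v$.

The orbit $O$ is a homogeneous fibration over $\Nbf(\Cbb)F_s$. Let $O_v\subset O$ be the locus where all the $v_i$ lie in $F^1H_\Cbb$. The description by graphs shows that $O_v$ is smooth of codimension $c'$ at $\Phi(s)$. It contains $\Phi(W)$.

Given a point of $O_v$, choose a lift $e+n$ of $1$ in $F^0E_\Cbb$ and put $\varphi=n(v_1\wedge v_2\wedge v_3)$. As $F^0V$ annihilates $v_1\wedge v_2\wedge v_3$, this defines a regular function $\varphi$ on $O_v$. On $W$ we have $\varphi(\Phi(t))=\nu_t(v_1\wedge v_2\wedge v_3)$. A tangent vector $\xi$ at a smooth point of $W$ kills all the $v_i$. If $v_1\neq0$, then by Lemma~\ref{adjoint}(2) the derivative of $\varphi\circ\Phi$ along $\xi$ is $2\langle\alpha_\xi(v_1,v_2),v_3\rangle$, which vanishes because both forms are holomorphic. Hence $\varphi$ is constant on $\Phi(W)$; this is trivial if $v_1=0$.

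On the other hand, an element $r$ of $\widehat\Nbf\cap R$ preserves $O_v$ and adds $r(v_1\wedge v_2\wedge v_3)$ to $\varphi$. Put $\epsilon=0$ if $\widehat\Nbf\cap R$ annihilates $v_1\wedge v_2\wedge v_3$, and $\epsilon=1$ otherwise. The Zariski closure of $\Phi(W)$ then has codimension at least $c'+\epsilon$ in $O$. Theorem~\ref{ax-schanuel} gives $d'-\dim W\geq c'+\epsilon$, and so
$$(d-d')+(\dim W-d+c)+\epsilon\ \leq\ c-c'\ \leq\ \sum_{j\in I}\dim\pfrak_jv\ \leq\ 3\sum_{j\in I}\rho_j.$$

The three terms on the left are non-negative. The map $\pi_I$ is constant on $S'$, so $d-d'\geq\delta(I)$. By \eqref{many moduli} the set $I$ must be empty. All three terms therefore vanish. Thus $S'=S$, $\widehat\Nbf=\widehat\Gbf$, $\dim W=d-c$ and $\epsilon=0$.
\end{proof}

\begin{corollary}\label{vanishing}
Assume \eqref{many moduli}. Let $t\in\Omega$ and $v_i\in F_t\cap U_i$ for $i=1,2,3$. Then $R$ annihilates $v_1\wedge v_2\wedge v_3$ in each of the following cases:

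(a) each $U_i$ is a good block or $H_0$;

(b) $U_1=U_3=H_\lfrak$ with $\lfrak\simeq\su(2,1)$, and $U_2$ is a good block or $H_0$.
\end{corollary}

\begin{proof}
The inequalities $\dim\pfrak_jv\leq3\rho_j$ follow from \eqref{cost}, together with $\dim\lfrak^{-1,1}=2$ in case (b). Proposition~\ref{three forms} gives the assertion for very general $t$. The spaces $F_t\cap U_i$ form vector bundles on $\Omega$, so it holds for all $t$ by continuity.
\end{proof}

The contradiction will come from the following criterion for a factor of the Jacobian to be constant.

\begin{lemma}[pencils with constant periods]\label{pencil}
Let $\Delta\ra\Omega$ be a holomorphic map from a disc with coordinate $t$, and let $\xi_t$ be the image of $\partial/\partial t$. Let $H'\subset H$ be a rational subspace which is a Hodge substructure for all $t\in\Delta$ and is irreducible for $t=0$. Let $\omega,\beta\in H'_\Cbb$ be linearly independent and lie in $F_t$ for all $t\in\Delta$. Let $\gamma_t\in F_t\cap H'_\Cbb$ be non-zero and depend holomorphically on $t$.

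Put $h_t=\omega/\beta:C_t\ra\Pbb^1$ and $\omega_\lambda=\omega-\lambda\beta$. Suppose that for all $(t,\lambda)$ in a non-empty open subset of $\Delta\times\Cbb$, the value $\lambda$ is regular for $h_t$ and
\begin{equation}\label{moments}
\sum_{P\in h_t^{-1}(\lambda)}x_{\omega_\lambda,\xi_t}(P)^r\,\Res_P\frac{\beta\gamma_t}{\omega_\lambda}=0\qquad\text{for all }r\geq0.
\end{equation}
Then $F_t\cap H'_\Cbb$ does not depend on $t\in\Delta$.
\end{lemma}

\begin{proof}
Shrink the open set to a bidisc on which $h_t^{-1}(\lambda)$ consists of distinct points $P_1,\dots,P_n$ depending holomorphically on $(t,\lambda)$. Choose branches of
$$z_i=\int_o^{P_i}\omega,\qquad w_i=\int_o^{P_i}\beta,\qquad\text{and put}\quad\psi_i=z_i-\lambda w_i.$$
Since $\partial_\lambda z_i=\lambda\,\partial_\lambda w_i$, we have $\partial_\lambda\psi_i=-w_i$. Since $\omega_\lambda$ has constant periods along $\Delta$, the function $x_i:=\partial_t\psi_i$ equals $x_{\omega_\lambda,\xi_t}(P_i)$.

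For fixed $t$ write $P_i^*\gamma_t=c_i\,d\lambda$. As $\beta/\omega_\lambda=1/(h_t-\lambda)$, condition \eqref{moments} reads $\sum_ix_i^rc_i=0$ for all $r\geq0$. By the Vandermonde determinant, the sum of the $c_i$ over the indices with $x_i\equiv x_1$ vanishes identically. As $c_1\not\equiv0$, one such index $i$ satisfies $c_i\not\equiv c_1$. For this index $\psi_1-\psi_i$ does not depend on $t$. Hence neither does
$$b(\lambda):=\partial_\lambda(w_1-w_i)=-\partial_\lambda^2(\psi_1-\psi_i).$$

Let $\Gamma_t$ be the normalization of the component of $C_t\times_{\Pbb^1}C_t$ which contains the arc $\lambda\mapsto(P_1,P_i)$. Consider the morphism of Hodge structures
$$\theta=\mathrm{pr}_1^*-\mathrm{pr}_2^*:H'\ra H^1(\Gamma_t,\Qbb).$$
For all but countably many $t$ we have $\theta(\gamma_t)\neq0$ and $H'$ is irreducible. Here we use that a given non-zero proper rational subspace of $H'$ is a Hodge substructure only on an analytic subset of $\Delta$ which misses $0$. For these $t$ the map $\theta$ is injective, so $\theta(\beta)=b(\lambda)\,d\lambda$ is a non-zero holomorphic form on $\Gamma_t$.

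In particular $b$ is an algebraic function of $\lambda$. Let $C'$ be the smooth projective curve with function field $\Cbb(\lambda,b)$. It is independent of $t$ and is dominated by $\Gamma_t$. The form $b\,d\lambda$ is holomorphic on $C'$, because its pull-back is holomorphic. Thus the rational Hodge substructures $\theta(H')$ and $H^1(C',\Qbb)$ of $H^1(\Gamma_t,\Qbb)$ have non-zero intersection. By irreducibility, $\theta$ embeds $H'$ in $H^1(C',\Qbb)$.

There are only countably many linear maps $H'\ra H^1(C',\Qbb)$, and such an embedding determines $F_t\cap H'_\Cbb$ as the preimage of $H^{1,0}(C')$. So $t\mapsto F_t\cap H'_\Cbb$ takes some value uncountably often, and it is constant.
\end{proof}

It remains to establish \eqref{moments}. The main case is that of an unbalanced ideal $\lfrak_0\simeq\su(p_0,q_0)$, with a large block $U_0$.

Fix a decomposition of each $B_\lfrak$ into large blocks. If $p_0\geq3$, let $\Bcal$ be the set of all these blocks. If $p_0=2$, let $\Bcal$ be the set of those with $\lfrak\neq\lfrak_0$. For $t\in\Omega$ and $0\neq\omega\in F_t\cap U_0$ put
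$$Y_\omega=\Hom_{\lfrak_0}(U_0,H_{\lfrak_0})\,\omega,\qquad Y=(F_t\cap H_0)+Y_\omega+\sum_{U\in\Bcal}U^{1,0}.$$
By Lemma~\ref{decomposition} we have $Y\subset F_t$, and $T_\omega$ kills the first two summands of $Y$.

\begin{lemma}[adjoint forms stay in $Y$]\label{closed}
Assume \eqref{many moduli}. Let $y$ belong to $F_t\cap H_0$, to $Y_\omega$, or to $U^{1,0}$ for some $U\in\Bcal$. If $\xi\in T_\omega$ and $\xi y=0$, then $\alpha_\xi(\omega,y)\in Y$.
\end{lemma}

\begin{proof}
Put $\alpha=\alpha_\xi(\omega,y)$, and let $\alpha_\lfrak\in F_t\cap H_\lfrak$ be its components. Its component in $H_0$ lies in $Y$ by definition. Note that $y$ lies in $H_0$ or in a large block.

Let $u\in F_t$ lie in a good block. If $p_0=2$, allow also any $u\in F_t\cap H_{\lfrak_0}$. By Corollary~\ref{vanishing}, $R$ annihilates $\omega\wedge y\wedge u$. Since $R$ is $\Gbf$-stable, Lemma~\ref{adjoint}(2) gives
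\begin{equation}\label{orthogonal}
\langle\alpha,\tau u\rangle=0\qquad\text{for all }\tau\in\Gbf(\Cbb)\text{ fixing }\omega\text{ and }y.
\end{equation}

If $\lfrak$ is not unbalanced, then it kills $\omega$ and $y$, and all its blocks are good. The span of the vectors $\tau u$ thus contains $H_\lfrak$, and $\alpha_\lfrak=0$.

Let $\lfrak\simeq\su(p,q)$ be unbalanced, and identify all its large blocks with one space $U$, on which $\lfrak_\Cbb$ acts as $\mathfrak{sl}(U)$. An element of $\mathrm{SL}(U)$ fixes $\omega$ and $y$ exactly when it fixes pointwise a certain subspace $\Sigma\subset U^{1,0}$. We have $\dim\Sigma\leq1$, except when $\lfrak=\lfrak_0$ and $p_0\geq3$, in which case $\dim\Sigma\leq2$. So $\dim\Sigma<p$ in all cases. The spaces $\tau U^{1,0}$ are all the $p$-dimensional subspaces containing $\Sigma$, and they span $U$. By \eqref{orthogonal}, $\alpha_\lfrak$ is orthogonal to the Lagrangian subspace $B_\lfrak$. Hence $\alpha_\lfrak\in F_t\cap B_\lfrak$.

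This space lies in $Y$ unless $\lfrak=\lfrak_0$ and $p_0=2$. In that case $\Sigma=\Cbb\omega$, and \eqref{orthogonal} says that $\alpha_\lfrak$ is also orthogonal to each of the Lagrangian subspaces $\tau(F_t\cap H_\lfrak)$. So $\alpha_\lfrak$ lies in $\bigcap_\tau\tau(F_t\cap B_\lfrak)$. The planes in $U$ which contain $\omega$ intersect in $\Cbb\omega$, so this intersection is $Y_\omega$.
\end{proof}

\begin{lemma}[stability under multiplication]\label{stable}
Assume \eqref{many moduli}. There is a non-empty open set of pairs $(t,\omega)$, with $t\in\Omega$ and $0\neq\omega\in F_t\cap U_0$, for which the following holds. Let $D$ be a set of zeros of $\omega$. Let $Y_D$ be the image of $Y$ in $\bigoplus_{P\in D}T_P^*C_t$, and let $X$ be the space of functions on $D$ spanned by $1$ and the $x_{\omega,\xi}$, $\xi\in T_\omega$. Then the span $XY_D$ of the products is stable under multiplication by $X$.
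\end{lemma}

\begin{proof}
Let $U\in\Bcal$ be a block of $\lfrak$, of type $(p,q)$. Consider the map
$$\{(t,\omega,y,y'):t\in\Omega,\ \omega\in F_t\cap U_0,\ y,y'\in F_t\cap U\}\ra U_0\times U\times U$$
which forgets $t$. Take $t$ very general and $v=(\omega,y,y')$ general. We have $\lfrak^{-1,1}=\Hom(U^{1,0},U^{0,1})$ and $p\geq2$, and also $p\geq3$ if $\lfrak=\lfrak_0$. Hence $\dim\pfrak v=q_0+2q$. By Proposition~\ref{three forms}, the fibre through $(t,v)$ has local dimension $d-q_0-2q$. This is the difference between the dimensions of the source and the target, so the map is a submersion on a dense open set.

At a point of this set, $\xi\mapsto(\xi\omega,\xi y,\xi y')$ is surjective onto $U_0^{0,1}\times U^{0,1}\times U^{0,1}$. We thus get a dense open set of pairs $(t,\omega)$ such that, for every $U\in\Bcal$ and for general $y,y'\in U^{1,0}$, the map
\begin{equation}\label{surjective}
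T_\omega\ra U^{0,1}\times U^{0,1},\qquad\xi\mapsto(\xi y,\xi y')
\end{equation}
is surjective.

Fix such a pair, write $x_\xi=x_{\omega,\xi}$, and restrict all forms to $D$. By Lemma~\ref{adjoint}(1) and Lemma~\ref{closed}, a form $y$ in one of the summands of $Y$ satisfies
\begin{equation}\label{one step}
x_\xi y\in Y_D\qquad\text{whenever }\xi\in T_\omega\text{ and }\xi y=0.
\end{equation}
We must show that $x_\xi x_\eta y\in XY_D$ for $\xi,\eta\in T_\omega$ and for $y$ in a spanning set of $Y$. If $y$ lies in $F_t\cap H_0$ or in $Y_\omega$, this follows at once from \eqref{one step}.

So let $y\in U^{1,0}$ be general, with $U\in\Bcal$, and choose $y'$ such that \eqref{surjective} is surjective. Choose $\zeta\in T_\omega$ with $\zeta y=\eta y$ and $\zeta y'=-\eta y$. Then $\eta-\zeta$ kills $y$ and $\zeta$ kills $y+y'$. By \eqref{one step},
$$x_\eta y+x_\zeta y'=x_{\eta-\zeta}\,y+x_\zeta(y+y')\in Y_D.$$
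By \eqref{surjective} again, we can write $\xi=\xi_1+\xi_2$ in $T_\omega$ with $\xi_1y=0$ and $\xi_2y'=0$. Then
$$x_\xi x_\eta y=x_\eta\,(x_{\xi_1}y)+x_{\xi_2}\,(x_\eta y+x_\zeta y')-x_\zeta\,(x_{\xi_2}y').$$
Each of the three expressions in parentheses lies in $Y_D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general bound}]
Take a counterexample with $d$ minimal, so that \eqref{many moduli} holds by Lemma~\ref{induction}. Let $H'\subset H$ be an irreducible rational $\Pbf$-submodule on which some $\Gbf_j$ acts non-trivially. It is a Hodge substructure at every point of $\Omega$, and it is irreducible at a very general point $s$. The algebra $\gfrak_j$ acts faithfully on it.

Suppose that $\omega,\beta\in F_s\cap H'_\Cbb$ are linearly independent and that each lies in a good block or in $H_0$. Proposition~\ref{three forms}, applied to $(\omega,\beta,0)$, gives a germ $W$ at $s$ which is Zariski dense in $S$ and along which $\omega$ and $\beta$ remain holomorphic. The non-constant morphism $\pi_{\{j\}}$ is not constant on $W$, so neither is $F_t\cap H'_\Cbb$. Choose a holomorphic disc $\Delta\ra W$ with centre $s$ on which $F_t\cap H'_\Cbb$ is not constant. We show that $H'$, $s$, $\omega$ and $\beta$ can be chosen so that \eqref{moments} holds, which contradicts Lemma~\ref{pencil}.

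\emph{Case 1: no ideal is unbalanced.} All blocks are good, so $R$ annihilates $\bigwedge^3F_t$ for every $t\in\Omega$, by Corollary~\ref{vanishing}. Take any $H'$ as above. If $\dim H'=2$, then $\dim\Dcal_j=1$, contrary to \eqref{many moduli}. So $\dim H'\geq4$. As $H'_\Cbb$ is a direct sum of blocks and a subspace of $H_0$, we can choose $\omega$ and $\beta$ as required.

Let $F_\Delta=\bigcap_{t\in\Delta}F_t$, and let $y\in F_\Delta$. For all $t,t'\in\Delta$ and $u\in F_{t'}$ we have $\omega_\lambda\wedge y\wedge u\in\bigwedge^3F_{t'}$. By Lemma~\ref{adjoint}(2), $\alpha_{\xi_t}(\omega_\lambda,y)$ is orthogonal to every $F_{t'}$. These subspaces are Lagrangian, so $\alpha_{\xi_t}(\omega_\lambda,y)\in F_\Delta$.

Starting from $y=\beta$ and using Lemma~\ref{adjoint}(1) repeatedly, we see that $x_{\omega_\lambda,\xi_t}^r\,\beta$ agrees with a holomorphic form at the zeros of $\omega_\lambda$, for every $r\geq0$. The residue theorem now gives \eqref{moments} with $\gamma_t=\beta$.

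\emph{Case 2: some $\lfrak_0\subset\gfrak_{j,\Rbb}$ is unbalanced.} Choose $H'$ with non-trivial action of $\Gbf_j$. Since $H'_\Cbb$ is stable under complex conjugation, it contains a large block $U_0$ of $\lfrak_0$.

If $p_0\geq3$, put $U_1=U_0$. If $p_0=2$, then all non-compact ideals of $\gfrak_{j,\Rbb}$ are isomorphic to $\su(2,1)$, and hence unbalanced. There are at least two of them, because $\delta(\{j\})>3$. In this case let $U_1\subset H'_\Cbb$ be a large block of one of them other than $\lfrak_0$. In both cases $F_t\cap U_1\subset Y$.

Choose $(s,\omega)$ in the open set of Lemma~\ref{stable}, with $s$ very general. Choose $\beta\in F_s\cap U_0$ independent of $\omega$, and take $\Delta$ as above. Let $\gamma_t$ be a nowhere vanishing holomorphic section of $F_t\cap U_1$ over $\Delta$.

For $(t,\lambda)$ near $(0,0)$, Lemma~\ref{stable} applies to $(t,\omega_\lambda)$. Restrict to the open subset where $\lambda$ is a regular value of $h_t$, take $D=h_t^{-1}(\lambda)$, and form $Y$ and $X$ for $\omega_\lambda$. The function $\beta/\omega_\lambda$ has simple poles along $D$ and no others. We therefore have a linear form
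$$\Lambda(y)=\sum_{P\in D}\Res_P\frac{\beta y}{\omega_\lambda}\qquad\text{on }\bigoplus_{P\in D}T_P^*C_t.$$
It vanishes on $Y_D$ by the residue theorem. For $\xi\in T_{\omega_\lambda}$, the class $\xi\beta$ lies in $B_{\lfrak_0}$, which is orthogonal to $H_0\oplus\bigoplus_\lfrak B_\lfrak$ and hence to $Y$. By Lemma~\ref{adjoint}(3), $\Lambda$ vanishes on all of $XY_D$. By Lemma~\ref{stable}, this space contains $x_{\omega_\lambda,\xi_t}^r\,\gamma_t$ for every $r\geq0$. This is \eqref{moments}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main theorem}]
The Torelli map is quasi-finite. Let $S$ be a smooth dense open subset of a component of the preimage of $Z$ in $\Mcal_g$ which dominates $Z$, and take the universal curve over $S$. Then $d=\dim Z$, and the very general Jacobian has multiplication by $K$ with the signature of $M$. Theorem~\ref{general bound} gives $\dim Z\leq3\sum\rho_j$, and the three assertions follow from Lemma~\ref{signature}.
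\end{proof}

\end{document}
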